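\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\ab}{\alpha_{\mathrm{begin}}}
\newcommand{\aend}{\alpha_{\mathrm{end}}}

\begin{document}

\title[From trees to covering numbers]{From trees to covering numbers: The log-correction for the maximum of arbitrary Gaussian processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
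We study how large the maximum of a Gaussian process can be when only its covering numbers are known. We show that variable speed branching Brownian motion (BBM) is extremal, including the sub-leading order. For instance, if a set of vectors of length at most $\sqrt t$ can be covered by $O(\e^r)$ balls of radius $\sqrt{t-r}$ for every $r\le t$, then the expected maximum of the associated process is at most $\sqrt2t-\frac3{2\sqrt2}\log t+O(\log\log t)$. The log-corrections for piecewise linear speed functions, those found by Alban, Bovier, Gros and Hartung near the identity, and the $t^{1/3}$-correction of Maillard and Zeitouni are universal upper bounds in the same sense, with their exact constants. The coverings need not be nested, and nothing else is assumed about the covariance or the dimension. The proof replaces the Markov property by an inequality for Gaussian measures restricted to convex sets, which we derive from Caffarelli's contraction theorem.
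\end{abstract}

\maketitle

\section{Introduction}

\subsection{Models and background}
Every centred Gaussian process with a finite index set can be written as
\[
X_v=\ip vZ,\qquad v\in T,
\]
where $T$ is a finite subset of a Euclidean space $H$ and $Z$ is a standard Gaussian vector in $H$. Let $N(T,\epsilon)$ be the least number of closed balls of radius $\epsilon$, with centres in $H$, that cover $T$. Dudley's bound \cite{Du} states that $\E\max_TX\le C\int_0^\infty\sqrt{\log N(T,\epsilon)}\dd\epsilon$. Like the majorising measure theorem \cite{Ta} and its recent information-theoretic forms \cite{Liu,PZ,Za}, it holds for all $T$, and it describes the maximum up to a constant factor.

Far more is known for processes indexed by trees. \emph{Variable speed branching Brownian motion} (VSBBM) \cite{DS} lives on a Galton--Watson tree with $n(s)$ particles at time $s$, where $\E n(s)=\e^s$. Given the tree, the positions at time $t$ are centred Gaussian, and two particles that split at time $xt$ have covariance $tA(x)$. The \emph{speed function} $A\colon[0,1]\to[0,1]$ is non-decreasing and right-continuous, with $A(0)=0$ and $A(1)=1$. The leading order of the maximum is $\sqrt2t\int_0^1\sigma$, where $\sigma^2$ is the derivative of the concave hull of $A$, see \cite{BK}. The next term depends on the shape of $A$.
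\begin{enumerate}[label=(\roman*)]
\item For $A(x)=x$ it is $-\frac3{2\sqrt2}\log t$, by Bramson \cite{Br}. For $A$ strictly below the identity, with $A'(0)<1<A'(1)$, it is $-\frac1{2\sqrt2}\log t$, see \cite{BH15}.
\item For two linear pieces with slopes $\sigma_1^2>\sigma_2^2$ it is $-\frac3{2\sqrt2}(\sigma_1+\sigma_2)\log t$, see \cite{BH14}.
\item For speed functions $A_t$ that approach the identity, Alban, Bovier, Gros and Hartung \cite{ABGH}, extending \cite{BH20}, showed that the $3$ in Bramson's correction can be replaced by other numbers between $1$ and $\infty$.
\item For smooth, strictly concave $A$ it is of order $t^{1/3}$, see \cite{FZ}. The constant involves the first zero of the Airy function \cite{MZ,Mal}.
\end{enumerate}
These corrections arise because the ancestral path of an extremal particle is a Brownian motion that must stay below a barrier. Bramson's correction has been extended to general log-correlated fields \cite{Ac,DRZ}. There the covariance is assumed to be close to the logarithm of the distance in a space of fixed dimension, which permits a comparison with a tree.

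We ask whether the corrections need such a structure. The ancestors at time $xt$ cover VSBBM by about $\e^{xt}$ balls of radius $\sqrt{t(1-A(x))}$, and we retain only this property. For $W\ge1$, let $\TT(t,A,W)$ be the class of all finite sets $T$, in Euclidean spaces of any dimension, such that $|v|^2\le t$ for $v\in T$ and
\begin{equation}\label{eq:class}
N\Big(T,\sqrt{t(1-A(x))}\Big)\le W\e^{xt}\qquad\text{for all }x\in[0,1].
\end{equation}
The coverings at different radii may be unrelated. Making them nested by taking intersections can multiply their sizes, which already changes the leading order. Moreover, the centres of the balls containing a given point need not resemble a Brownian path.

We consider three classes of speed functions. The first two contain the classes with the same names in \cite{ABGH}.

\begin{assumption}[Case A]\label{as:A}
There are $\ell\ge1$ and $\varepsilon_0>0$ such that, for large $t$, the function $A_t$ is continuous and consists of $\ell$ linear pieces, with lengths $b_1,\dots,b_\ell$ and slopes $\sigma_1^2>\dots>\sigma_\ell^2$. These may depend on $t$, and they satisfy $\varepsilon_0\le\sigma_k\le1/\varepsilon_0$ and
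\[
\min\{b_k,b_{k+1}\}\,t\,(\sigma_k-\sigma_{k+1})^2\ge t^{\varepsilon_0},\qquad1\le k<\ell.
\]
\end{assumption}

\begin{assumption}[Case B]\label{as:B}
There are $\ab,\aend\in[0,1/2]$ and $C_0<\infty$ such that, for large $t$,
\begin{align*}
A_t(x)&\ge x-C_0xt^{-\ab}&&\text{for }0\le x\le t^{2\ab-1},\\
A_t(1-x)&\ge1-x-C_0xt^{-\aend}&&\text{for }0\le x\le t^{2\aend-1}.
\end{align*}
\end{assumption}

\begin{assumption}[Case C]\label{as:C}
The function $A_t=A$ does not depend on $t$. The derivative $\sigma^2$ of its concave hull is bounded away from $0$ and $\infty$. On an open set $U\subset(0,1)$, the function $\sigma$ is of class $C^2$ and $\sigma'<0$.
\end{assumption}

\subsection{Results}
Let $-\mathfrak a=-2.338\ldots$ be the largest zero of the Airy function. In Cases A, B and C, respectively, set
\begin{align}
m(t)&\equiv\sqrt2t\sum_{k=1}^\ell\sigma_kb_k-\frac3{2\sqrt2}\Big(\sum_{k=1}^\ell\sigma_k\log(b_kt)+2\sum_{k=1}^{\ell-1}\sigma_k\log(\sigma_k-\sigma_{k+1})\Big),\label{eq:mA}\\
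m(t)&\equiv\sqrt2t-\frac{1+2(\ab+\aend)}{2\sqrt2}\log t,\label{eq:mB}\\
m(t)&\equiv\sqrt2t\int_0^1\sigma(x)\dd x-\frac{\mathfrak a}{\sqrt2}\,t^{1/3}\int_U\sigma(x)^{1/3}|\sigma'(x)|^{2/3}\dd x.\label{eq:mC}
\end{align}

\begin{theorem}\label{thm:main}
Let $(A_t)$ satisfy Assumption \ref{as:A}, \ref{as:B} or \ref{as:C}. There are a constant $C$ and a function $\omega$, with $\omega(t)=C\log\log t$ in Cases A and B and $\omega(t)=o(t^{1/3})$ in Case C, such that the following holds for large $t$. For all $W\ge1$, all $T\in\TT(t,A_t,W)$ and all $y\ge1$,
\[
\P\Big(\max_{v\in T}X_v>m(t)+\omega(t)+C(y+\log W)\Big)\le\e^{-y}.
\]
\end{theorem}

Together with the known results for trees, this gives the best possible entropy bound to second order.

\begin{theorem}\label{thm:sharp}
Let $\mathcal M(t)$ be the supremum of $\E\max_TX$ over $T\in\TT(t,A_t,2)$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $A_t$ is the identity, or a fixed concave function with two linear pieces, or that it satisfies Assumption 1.1 or 1.2 of \cite{ABGH}. Then $\mathcal M(t)=m(t)+O(\log\log t)$. In particular, for the identity,
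\[
\mathcal M(t)=\sqrt2t-\frac3{2\sqrt2}\log t+O(\log\log t).
\]
\item Suppose that $A'=\sigma^2$ with $\sigma\in C^2([0,1])$, $\sigma>0$ and $\sigma'<0$ on $[0,1]$. Then $\mathcal M(t)=m(t)+o(t^{1/3})$, with $U=(0,1)$ in \eqref{eq:mC}.
\end{enumerate}
\end{theorem}

Thus the sub-leading corrections are forced by metric entropy alone. Since \eqref{eq:class} is inherited by subsets, there is no corresponding lower bound for individual $T$. We do not know whether $O(\log\log t)$ can be replaced by $O(1)$, and in Case C we do not reach the third, logarithmic, term of \cite{MZ}.

\subsection{Outline of the paper}
Section \ref{sec:notation} fixes notation, and Section \ref{sec:prelim} collects Gaussian inequalities and two estimates for Brownian motion. In Section \ref{sec:loc} we localise $Z$ in a convex set, which takes the role of Bramson's barrier. We follow the exponential moments of $X_v$ on this set while their parameter increases. The use of a varying parameter resembles the integrals over the signal strength in \cite{PZ,Za}. The main new step is Proposition \ref{prop:step}. It shows that each group of new barriers is essentially as effective as it would be for an unconditioned Gaussian vector, whatever barriers were imposed before. Section \ref{sec:proofs} contains the proofs of the theorems. One Gaussian estimate is postponed to Appendix \ref{sec:app}.

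\section{Notation}\label{sec:notation}
We write $\gamma$ for the law of $Z$, $B$ for a standard Brownian motion, and $\tau\equiv\log t$. Throughout, $t$ is large. Constants and error terms do not depend on $H$, $T$, $W$, $y$ or on the point $v\in T$ under consideration.

Let $\bar A$ be $A_t$ in Case A, the identity in Case B, and the concave hull of $A$ in Case C. In Case B we put $\ell=1$. We use the variance $r=t\bar A(x)\in[0,t]$ as parameter and call it the \emph{level}. Set
\[
R(r)\equiv t\bar A^{-1}(r/t)+\Lambda,\qquad\beta(r)\equiv\sqrt{2R'(r)},
\]
where $\Lambda\equiv y+\log W+9\log\tau$ in Cases A and B, and $\Lambda\equiv y+\log W+\log t$ in Case C. The function $\beta$ is non-decreasing and bounded away from $0$ and $\infty$, and $\int_0^t\beta$ is the leading term of $m(t)$.

By \eqref{eq:class}, for each level $r$ there is a set $T_r\subset H$ with $|T_r|\le W\e^{R(r)-\Lambda}$ such that each $v\in T$ has a \emph{centre} $c\in T_r$ with
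\begin{equation}\label{eq:net}
|v-c|^2\le t-r+f(r),\qquad f(r)\equiv t\big(\bar A(x)-A_t(x)\big)_+.
\end{equation}
We take $T_t=T$. In Case A we have $f=0$. In Case C, $f$ vanishes at the extreme points of the graph of $R$, because $A$ is upper semicontinuous.

For $u>0$, let
\[
\phi(u,r)\equiv\int_0^r\beta-\frac{R(r)}u+\frac{u(t-r)}2.
\]
Then
\begin{equation}\label{eq:dphi}
\partial_u\phi=\frac{R(r)}{u^2}+\frac{t-r}2,\qquad\partial_r\phi=-\frac{(u-\beta(r))^2}{2u},
\end{equation}
and therefore
\begin{equation}\label{eq:phidiff}
s'\big(\phi(s',r')-\phi(s,r)\big)=(s'-s)\Big(\frac{R(r)}s+\frac{s'(t-r)}2\Big)-\frac12\int_r^{r'}(s'-\beta)^2.
\end{equation}
For a closed convex set $K\subset H$ with $\gamma(K)>0$, define
\[
h_K(w)\equiv\log\int_K\e^{\ip wz}\gamma(\mathrm dz),\qquad\Phi_K(u,c)\equiv\frac{h_K(uc)}u.
\]
We call $u$ the \emph{tilt}. The quantity that we track is the \emph{excess}
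\[
\XX_K(u,r)\equiv\max_{v\in T}\Phi_K(u,v)-\phi(u,r).
\]

\section{Preliminaries}\label{sec:prelim}
We begin with two consequences of the Pr\'ekopa--Leindler inequality \cite{Pr}. The second is Maurey's property $(\tau)$ \cite{Mau} with unequal weights.

\begin{lemma}\label{lem:PL}
\begin{enumerate}[label=(\roman*)]
\item The function $w\mapsto h_K(w)-|w|^2/2=\log\gamma(K-w)$ is concave.
\item If $\frac23g_1(z)+\frac13g_2(z')\le\frac19|z-z'|^2$ for all $z,z'\in H$, then $(\E\e^{g_1(Z)})^2\,\E\e^{g_2(Z)}\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the log-concavity of $\gamma$. If $\varphi$ is the density of $\gamma$, the hypothesis of (ii) says that $(\e^{g_1}\varphi)(z)^{2/3}(\e^{g_2}\varphi)(z')^{1/3}\le\varphi(\frac23z+\frac13z')$, so the Pr\'ekopa--Leindler inequality applies.
\end{proof}

\begin{lemma}[Caffarelli \cite{Ca}]\label{lem:Caff}
Let $K$ be convex with $\gamma(K)>0$. There is a convex $C^1$ function $\psi$ such that $Z-\nabla\psi(Z)$ has law $\gamma(\,\cdot\mid K)$ and
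\begin{equation}\label{eq:coco}
|\nabla\psi(z)-\nabla\psi(z')|^2\le\ip{\nabla\psi(z)-\nabla\psi(z')}{z-z'}\qquad\text{for all }z,z'.
\end{equation}
\end{lemma}

\begin{proof}
By Caffarelli's theorem, in the form \cite[Theorem 2.2]{GJ}, $\gamma(\,\cdot\mid K)$ is the image of $\gamma$ under a $1$-Lipschitz gradient $\nabla g$ of a convex function. Then $\psi=|\cdot|^2/2-g$ is also convex with $1$-Lipschitz gradient. Every such function satisfies \eqref{eq:coco}, see \cite{BaHa}.
\end{proof}

The next lemma is a variant of the comparison inequalities of Slepian \cite{Sl} and Kahane \cite{Ka}.

\begin{lemma}\label{lem:comp}
Let $(V_k)$ and $(V_k')$ be centred Gaussian vectors with $\E V_k^2\le\E(V_k')^2$ and $\E(V_j-V_k)^2\ge\E(V_j'-V_k')^2$ for all $j,k$. Then, for $\varrho>0$ and real numbers $g_k$,
\[
\E\e^{\varrho\min_k(g_k+V_k)}\le\E\e^{\varrho\min_k(g_k+V'_k)}.
\]
\end{lemma}

\begin{proof}
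Let $F(x)=(\sum_k\e^{-N(g_k+x_k)})^{-\varrho/N}$. Then $\partial_kF\ge0$, $\partial_j\partial_kF\ge0$ for $j\ne k$, and $\sum_j\partial_j\partial_kF=\varrho\,\partial_kF$. With $\delta_{jk}=\E V'_jV'_k-\E V_jV_k$, this gives
\[
\sum_{j,k}\delta_{jk}\partial_j\partial_kF=\varrho\sum_k\delta_{kk}\partial_kF-\frac12\sum_{j\ne k}(\delta_{jj}+\delta_{kk}-2\delta_{jk})\partial_j\partial_kF\ge0.
\]
Gaussian interpolation yields $\E F(V)\le\E F(V')$. Let $N\uparrow\infty$.
\end{proof}

The last two lemmas are the sources of the $t^{1/3}$-correction and of the log-correction, respectively.

\begin{lemma}\label{lem:airy}
Let $\Xi_J\equiv\E\exp\big(J\min_{0\le x\le J}(x^2/2-Jx-B_x)\big)$. For $J\ge2$,
\[
\log\Xi_J\le-J^3/6-2^{-1/3}\mathfrak aJ+\log J+C.
\]
\end{lemma}

\begin{proof}
Let $B^*=\max_{[0,J]}B$. By the Cameron--Martin formula, $\Xi_J=\e^{-J^3/6}\E\exp(-\int_0^J(B^*-B))$. Integrating over $z\in(B^*,B^*+1/J)$ shows that the last expectation is at most
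\[
\e J\int_0^\infty\E\Big[\e^{-\int_0^J(z-B)};B^*<z\Big]\dd z=\e J\,\ip1{\e^{-J\mathcal H}1}_{L^2(0,\infty)}.
\]
Here $\mathcal H=-\frac12\partial_z^2+z$ with Dirichlet condition at $0$, whose lowest eigenvalue is $2^{-1/3}\mathfrak a$. The function $\e^{-\mathcal H}1(z)\le\e^{-z+1/6}$ is square integrable, so the scalar product is at most $C\exp(-2^{-1/3}\mathfrak a(J-2))$.
\end{proof}

\begin{lemma}\label{lem:pers}
Consider at most $2\ell$ geometric progressions in $[1,t]$ with ratio $1+\tau^{-3}$, the $i$-th running from $d_i^-$ to $d_i^+$. Let $(d_k)$ list all their terms. Let $(V_k)$ be a centred Gaussian vector with unit variances such that $\E V_jV_k\le\vartheta_{jk}+M\tau^{-3}$. Here $\vartheta_{jk}=(d_j\wedge d_k)/\sqrt{d_jd_k}$ within a progression, and $\vartheta_{jk}=0$ otherwise. Then, with $C=C(M,\ell)$,
\[
\P(V_k\le M/\tau\text{ for all }k)\le C\prod_i\sqrt{d_i^-/d_i^+}.
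\]
\end{lemma}

\begin{proof}
The product is at least $t^{-\ell}$, so we may discard events of probability $O(t^{-\ell})$. Let $V_k'=B_{d_k}/\sqrt{d_k}$, with an independent Brownian motion for each progression. Let $N$ and $N_k$ be further independent standard Gaussians. By Slepian's lemma, $\max_k(V_k+\sqrt{M\tau^{-3}}N_k)$ is stochastically larger than $\max_k(V'_k+\sqrt{M\tau^{-3}}N)$.

There are $O(\tau^4)$ indices. We may therefore assume that $|N|,|N_k|\le C\sqrt\tau$, and that $B$ oscillates by at most $C\sqrt{d_k}/\tau$ between $d_k$ and the next term. It remains to bound, for each progression,
\[
\P\big(B_x\le g(x)\text{ for all }x\in[d^-,d^+]\big),\qquad g(x)=C\sqrt x/\tau.
\]
Extend $g$ linearly to $[0,d^-]$, with $g(0)=0$. Then $\int_0^{d^+}(g')^2\le C/\tau$. By the Cameron--Martin formula and H\"older's inequality with exponent $\tau$, the probability is at most $C\,\P(B\le0\text{ on }[d^-,d^+])^{1-1/\tau}$. By the arcsine law, this is at most $C\sqrt{d^-/d^+}$.
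\end{proof}

\section{Localisation in convex sets}\label{sec:loc}

\subsection{Barriers}
To \emph{prune} a convex set $K$ with tilt $u$, at a given finite set of levels, means to replace it by
\begin{equation}\label{eq:prune}
\big\{z\in K\colon\ip cz\le\Phi_K(u,c)+R(r)/u\text{ for all these levels }r\text{ and all }c\in T_r\big\}.
\end{equation}
This set is convex. By Markov's inequality, each $c\in T_r$ removes Gaussian measure at most $\e^{-R(r)}$, so each level removes at most $W\e^{-\Lambda}$.

We start from $K=H$. We will use at most $\tau^9$ pairs of a tilt and a level in Cases A and B, and at most $t$ pairs in Case C. By the choice of $\Lambda$, all sets that occur satisfy
\begin{equation}\label{eq:mass}
\gamma(K)\ge1-\e^{-y}.
\end{equation}

\begin{lemma}[One barrier]\label{lem:one}
Let $K'$ be obtained by pruning $K$ with tilt $u$, at levels that include $r$. Then, for all $c\in H$, $c'\in T_r$ and $u'\ge u$,
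\[
\Phi_{K'}(u',c)\le\Phi_K(u,c)+\int_u^{u'}\Big(\frac{R(r)}{x^2}+\frac{|c-c'|^2}2\Big)\dd x.
\]
In particular, $\XX_{K'}(u',r)\le\XX_K(u,r)$ if $f(r)=0$.
\end{lemma}

\begin{proof}
Let $\eta=c-c'$. By \eqref{eq:prune},
\[
h_{K'}(u'c)\le h_K(uc'+u'\eta)+\frac{u'-u}u\big(h_K(uc')+R(r)\big).
\]
By Lemma \ref{lem:PL}(i), $g(x)=h_K(uc'+x\eta)-x^2|\eta|^2/2$ is concave, so $g(u')+\frac{u'-u}ug(0)\le\frac{u'}ug(u)$. Insert this and divide by $u'$. The last claim follows from \eqref{eq:net} and \eqref{eq:dphi}.
\end{proof}

A \emph{block} consists of levels $r_0<\dots<r_n$ and tilts $s=u_0<\dots<u_N$. Let $K'$ be obtained from $K$ by pruning successively with $u_0,\dots,u_N$, each time at all levels of the block. Fix $v\in T$. Let $c_k$ be its centre at level $r_k$, and put $\eta_k\equiv v-c_k$ and $R_k\equiv R(r_k)$.

A \emph{schedule} for $k$ is a map $j\colon[s,\infty)\to\{0,\dots,n\}$ that is constant on each $[u_i,u_{i+1})$ and equals $k$ on $[u_N,\infty)$. Its \emph{cost} is
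\begin{equation}\label{eq:cost}
\int_s^\infty\Big(\frac{R_{j(u)}}{u^2}+\frac{|c_k-c_{j(u)}|^2}2\Big)\dd u.
\end{equation}
Let $D_k$ be the minimal cost. Applying Lemma \ref{lem:one} to $c=c_k$ on each interval $[u_i,u_{i+1}]$, and then \eqref{eq:prune} with tilt $u_N$, gives
\begin{equation}\label{eq:barrier}
\ip{c_k}z\le\Phi_K(s,c_k)+D_k\qquad\text{for all }z\in K'.
\end{equation}

\subsection{A substitute for the Markov property}
We now bound the joint effect of the barriers \eqref{eq:barrier} in terms of the affine functions
\[
G_k(z)\equiv D_k+\frac s2|\eta_k|^2+\ip{\eta_k}z,\qquad0\le k\le n,
\]
which do not involve $K$.

\begin{proposition}[One block]\label{prop:step}
Let $s'=(1+\theta)s$ with $0<\theta\le1/4$, and let $\kappa=1/(1+4\theta)$. Let $\rho_0,\dots,\rho_n\ge0$ have sum $s'-s$. Then
\begin{multline*}
s'\big(\Phi_{K'}(s',v)-\Phi_K(s,v)\big)\le\kappa\log\E\e^{(s'-s)\min_kG_k(Z)}\\
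+(1-\kappa)\log\E\e^{\sum_k\rho_kG_k(Z)}+2\theta\log(n+1).
\end{multline*}
\end{proposition}

\begin{proof}
For $c\in H$, let $\LL_c(z)=s\ip cz-h_K(sc)$, so that $\int_K\e^{\LL_c}\dd\gamma=1$. Apply Lemma \ref{lem:Caff} to $K-sv$ and put $Y(z)=sv+z-\nabla\psi(z)$. Then $Y(Z)$ has density $\mathbf 1_K\e^{\LL_v}$ with respect to $\gamma$. Hence
\begin{equation}\label{eq:start}
\e^{s'(\Phi_{K'}(s',v)-\Phi_K(s,v))}=\E\big[\e^{\theta\LL_v(Y(Z))};Y(Z)\in K'\big].
\end{equation}
Let $\xi_k=-s\eta_k$ and
\[
Q_k(z)\equiv\LL_v(Y(z))-\LL_{c_k}(Y(z))+\ip{\xi_k}z-|\xi_k|^2/2.
\]
Note that $Q_k$ equals $\ip{\xi_k}{\nabla\psi}$ plus a constant. By \eqref{eq:barrier},
\begin{equation}\label{eq:each}
\LL_v(Y(z))\le sG_k(z)+Q_k(z)\qquad\text{for all }k,\text{ if }Y(z)\in K'.
\end{equation}

\emph{Step 1: The errors $Q_k$ have exponential tails.} By the Cameron--Martin formula,
\[
\E\e^{-Q_k(Z+\xi_k)}=\E\e^{\LL_{c_k}(Y(Z))-\LL_v(Y(Z))}=1.
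\]
For $z,z'\in H$, let $p=\nabla\psi(z+\xi_k/4)-\nabla\psi(z'+\xi_k)$. By \eqref{eq:coco},
\[
\tfrac34\ip p{\xi_k}\le\ip p{z-z'}-|p|^2\le\tfrac14|z-z'|^2.
\]
This means that $Q_k(z+\xi_k/4)-Q_k(z'+\xi_k)\le|z-z'|^2/3$. Lemma \ref{lem:PL}(ii), with $g_1=\frac12Q_k(\cdot+\xi_k/4)$ and $g_2=-Q_k(\cdot+\xi_k)$, gives $\E\e^{g_1(Z)}\le1$. Thus
\begin{equation}\label{eq:tail}
\E\e^{\EE(Z)/2}\le n+1,\qquad\text{where }\EE(z)\equiv\max_kQ_k(z+\xi_k/4).
\end{equation}

\emph{Step 2: Averages of the errors can be shifted.} The weight $\e^{\sum\rho_jG_j}$ shifts $Z$ by $\bar\eta=\sum_j\rho_j\eta_j$, which may be a long vector. Write $\theta_j=\rho_j/s$, so that $\sum_j\theta_j=\theta$ and $\bar\eta=-\sum_j\theta_j\xi_j$. Adding the tangent inequalities for $\psi$ along the cycle $z$, $z+\bar\eta$, $z+\xi_k/4$ gives
\[
\ip{\nabla\psi(z+\bar\eta)}{\xi_k/4-\bar\eta}\le\ip{\nabla\psi(z)}{-\bar\eta}+\ip{\nabla\psi(z+\xi_k/4)}{\xi_k/4}.
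\]
Convexity also gives $Q_j(z)\le Q_j(z+\xi_j/4)$. Therefore, for every $k$,
\begin{equation}\label{eq:shift}
\sum_j\theta_jQ_j(z+\bar\eta)+\tfrac14Q_k(z+\bar\eta)\le\sum_j\theta_jQ_j(z)+\tfrac14Q_k(z+\xi_k/4)\le(\theta+\tfrac14)\EE(z).
\end{equation}

\emph{Step 3: Conclusion.} Add the inequalities \eqref{eq:each} with weights $\theta_j$, and add once more, with weight $1/4$, the one for which $G_k(z)$ is minimal. Use \eqref{eq:shift} and multiply by $\theta/(\theta+\frac14)=1-\kappa$. If $Y(z)\in K'$, this gives
\[
\theta\LL_v(Y(z))\le\kappa(s'-s)\min_kG_k(z)+(1-\kappa)\Big(\sum_j\rho_jG_j(z)+(\theta+\tfrac14)\EE(z-\bar\eta)\Big).
\]
Insert this into \eqref{eq:start} and apply H\"older's inequality with exponents $1/\kappa$ and $1/(1-\kappa)$. By the Cameron--Martin formula,
\[
\E\e^{\sum\rho_jG_j(Z)+(\theta+1/4)\EE(Z-\bar\eta)}=\E\e^{\sum\rho_jG_j(Z)}\;\E\e^{(\theta+1/4)\EE(Z)}.
\]
By \eqref{eq:tail} and Jensen's inequality, the last factor is at most $(n+1)^{2(\theta+1/4)}$. Its power $1-\kappa$ is $(n+1)^{2\theta}$.
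\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:sharp}}\label{sec:proofs}
At the start we have $\XX_H(u,0)\le\Lambda/u$, since $\Phi_H(u,v)=u|v|^2/2$. At the end we prune once more at level $t$. Since $T_t=T$, every $z$ in the resulting set satisfies
\begin{equation}\label{eq:end}
\max_{v\in T}\ip vz\le\int_0^t\beta+\XX_K(u,t).
\end{equation}
In view of \eqref{eq:mass}, it suffices to lower the excess by the sub-leading term of $m(t)$ while the level runs from $0$ to $t$.

\subsection{Proof of Theorem \ref{thm:main} in Cases A and B}\label{sec:AB}
Here $R$ is piecewise linear. Let $\rho\equiv\tau^{-5}$, and cut $[0,t]$ at the points where $\beta$ jumps by at least $2\rho$. Each of the resulting intervals carries one block, which we now describe.

Let $\beta_1<\dots<\beta_\nu$ be the values of $\beta$ on the interval, and $L_1,\dots,L_\nu$ the lengths of the corresponding pieces. Put
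\[
s=\beta_0\equiv\beta_1-\rho,\qquad s'=\beta_{\nu+1}\equiv\beta_\nu+\rho.
\]
We refer to levels by their indices. They are of two kinds.
\begin{itemize}
\item The \emph{corners} $0=q_0<\dots<q_\nu=n$ are the endpoints of the pieces. They have weights $\rho_{q_i}\equiv\beta_{i+1}-\beta_i\le2\rho$.
\item For each corner $q$ and each adjacent piece of the block, we take the points of that piece whose distance from $r_q$ is
\[
\tau^8\rho_q^{-2}(1+\tau^{-3})^j,\qquad j=0,1,\dots,
\]
as long as this is at most $\tau^{-6}L^*$. In Case A, $L^*$ is the length of the piece. In Case B, $L^*=t^{2\ab}$ at the left corner and $L^*=t^{2\aend}$ at the right corner. These \emph{ordinary} levels $k$ have weight $0$ and \emph{anchor} $p(k)\equiv q$.
\end{itemize}
The anchor of the corner $q_i$, $i\ge1$, is $q_{i-1}$. Let $d_k\equiv|r_k-r_{p(k)}|$ for $k\ge1$, and $f_k\equiv f(r_k)$. The construction and Assumptions \ref{as:A} and \ref{as:B} give
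\begin{equation}\label{eq:scales}
\sqrt{d_k}\ge\tau^4/\rho_q\ge\tau^9/2\quad\text{for every corner }q\in\{k,p(k)\},\qquad f_k\le\sqrt{d_k}/\tau,
\end{equation}
and $f_q=0$ at all corners. The tilts of the block are $\beta_0,\dots,\beta_\nu$, together with those of the numbers $\beta_i\pm\tau^4/\sqrt{d_k}$, $q_{i-1}<k\le q_i$, that are at least $s$. There are $O(\tau^4)$ levels and $O(\tau^4)$ tilts. Below, sums over $q$ run over the corners.

Fix $v\in T$. We measure how far its centres are from a Brownian path by
\[
\Delta_{jk}\equiv\tfrac12\big(|c_j-c_k|^2-|r_j-r_k|\big).
\]
The \emph{standard schedule} for $k$ equals $q_i\wedge k$ on $[\beta_i,\beta_{i+1})$ for $i<\nu$, and $k$ on $[\beta_\nu,\infty)$. Summation by parts and $R'=\beta^2/2$ show that its cost is
\[
D_k^0=\frac{R_0}s+\frac12\int_{r_0}^{r_k}\beta+\frac12\sum_{q<k}\rho_q|c_k-c_q|^2.
\]
Define
\[
\Gamma_k\equiv(D_k^0-D_k)+\frac{s'}2\big(t-r_k+f_k-|\eta_k|^2\big),\qquad
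g_k\equiv\frac{R_0}s+\frac{s'(t-r_0)}2-\frac12\int_{r_0}^{r_k}(s'-\beta).
\]
Both summands of $\Gamma_k$ are non-negative, and
\begin{equation}\label{eq:Dk}
D_k+\frac{s'}2|\eta_k|^2=g_k-\Gamma_k+\frac{s'}2f_k+\frac12\sum_{q<k}\rho_q|c_k-c_q|^2.
\end{equation}
Since $s'-\beta(r)=\sum_{q\colon r_q>r}\rho_q$, we get, using \eqref{eq:phidiff} for the second identity,
\begin{equation}\label{eq:gk}
g_k=g_n+\frac12\sum_{q>k}\rho_q(r_q-r_k),\qquad\sum_q\rho_qg_q=s'\big(\phi(s',r_n)-\phi(s,r_0)\big)\equiv\Sigma.
\end{equation}
Recall that $\bar\eta=\sum_q\rho_q\eta_q$, and note that $2\ip{\eta_j}{\eta_k}=|\eta_j|^2+|\eta_k|^2-|c_j-c_k|^2$. By \eqref{eq:Dk} and \eqref{eq:gk},
\begin{align}
\log\E\e^{\sum_q\rho_qG_q(Z)}&=\sum_q\rho_q\Big(D_q+\frac{s'}2|\eta_q|^2\Big)-\frac12\sum_{q<q'}\rho_q\rho_{q'}|c_q-c_{q'}|^2\notag\\
&=\Sigma-\sum_q\rho_q\Gamma_q.\label{eq:first}
\end{align}
In the same way, $G_k(Z+\bar\eta)$ equals $-\zeta_k$ plus a term that does not depend on $k$, where
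\begin{equation}\label{eq:zeta}
\zeta_k\equiv\ip{c_k}Z+\Gamma_k+\sum_{q>k}\rho_q\Delta_{kq}-\frac{s'}2f_k.
\end{equation}
The Cameron--Martin formula therefore gives $\E\e^{(s'-s)\min_kG_k(Z)}=\e^\Sigma\,\Pi$, with
\[
\Pi\equiv\e^{-\sum_q\rho_q\Gamma_q}\,\E\exp\Big(-\sum_q\rho_q\big(\max_k\zeta_k-\zeta_q\big)\Big).
\]
The next lemma bounds $\Pi$ for every configuration of centres. It is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:gauss}
We have $\Pi\le\tau^C\Theta$, where $\Theta\equiv\prod_{i=1}^\nu L_i^{-3/2}\prod_{i=1}^{\nu-1}\rho_{q_i}^{-3}$ in Case A and $\Theta\equiv t^{-1/2-\ab-\aend}$ in Case B.
\end{lemma}

We apply Proposition \ref{prop:step}, with $\theta=O(\tau^{-5})$. By \eqref{eq:first} and Lemma \ref{lem:gauss},
\begin{equation}\label{eq:gain}
\XX_{K'}(s',r_n)\le\XX_K(s,r_0)+\frac\kappa{s'}\log\Theta+C\log\tau.
\end{equation}
At a cut, the value $s'$ of one block is at most the value $s$ of the next. By Lemma \ref{lem:one}, one pruning takes us from the former to the latter without increasing the excess.

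It remains to sum \eqref{eq:gain} over the blocks. For each piece of a block, $\kappa/s'=1/\beta_i+O(\tau^{-5})$, and each factor of $\Theta$ has logarithm $O(\tau)$. In Case B we have $\beta=\sqrt2$, and we obtain the logarithmic term of \eqref{eq:mB}. In Case A, the $k$-th piece of $A_t$ has $\beta=\sqrt2/\sigma_k$ and length $\sigma_k^2b_kt$, and the following jump of $\beta$ is comparable to $\sigma_k-\sigma_{k+1}$. At a cut, $\log(\sigma_k-\sigma_{k+1})=O(\log\tau)$. So we obtain the logarithmic terms of \eqref{eq:mA} up to $O(\log\tau)$. By \eqref{eq:mass} and \eqref{eq:end}, this proves Theorem \ref{thm:main} in Cases A and B.\qed

\subsection{Proof of Theorem \ref{thm:main} in Case C}
Fix $\varepsilon\in(0,1)$. The integral over $U$ in \eqref{eq:mC} is finite, since $\sigma$ is monotone and bounded. Choose finitely many disjoint compact intervals in $U$ that carry a fraction at least $1-\varepsilon$ of it. Let $I$ be their image under $x\mapsto t\bar A(x)$. On $I$ we have $f=0$, $\beta'\asymp1/t$ and $\beta''=O(t^{-2})$.

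For $J\ge2$ and $n\ge2$, put $y_k=kJ/n$, $y_k'=(1-1/n)y_k$ and
\[
\Xi_{J,n}\equiv\E\exp\Big(J\min_{0\le k\le n}\big(y_k^2/2-Jy_k'-B_{y_k'}\big)\Big).
\]
By bounded convergence, $\Xi_{J,n}\to\Xi_J$ as $n\uparrow\infty$. By Lemma \ref{lem:airy} we can fix $J$ and $n$ such that
\begin{equation}\label{eq:Jn}
\log\Xi_{J,n}+J^3/6<-(1-\varepsilon)2^{-1/3}\mathfrak aJ.
\end{equation}
Error terms in this subsection may depend on these choices.

We fill $I$, up to a remainder of length $O(t^{2/3})$, with consecutive intervals $[r_0,r_0+L]$, where $L=J\lambda^{-2/3}$ and $\lambda=\beta'(r_0)$. For such an interval, let
\[
s=\beta(r_0),\qquad s'=\beta(r_0+L),\qquad\varrho\equiv s'-s=(1+o(1))J\lambda^{1/3}.
\]
Its block has the levels $r_k=r_0+x_k$, where $x_k=kL/n$, and the two tilts $s$ and $u_1=s(1+\frac1{2n})$. We put the whole weight $\varrho$ on level $0$. With $\Sigma_0\equiv\varrho\,(R_0/s+s'(t-r_0)/2)$, equation \eqref{eq:phidiff} reads
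\begin{equation}\label{eq:phiC}
s'\big(\phi(s',r_n)-\phi(s,r_0)\big)=\Sigma_0-J^3/6+o(1).
\end{equation}

Fix $v\in T$. The constant schedule gives $D_k\le R_k/s$. By Taylor expansion,
\begin{equation}\label{eq:GC}
G_k(Z)\le\frac{R_0}s+\frac{s(t-r_0)}2+\frac{\lambda x_k^2}2+\ip{\eta_k}Z-\Big(\frac{R_k}s-D_k\Big)+O(1).
\end{equation}
In particular,
\begin{equation}\label{eq:single}
\log\E\e^{\varrho G_k(Z)}\le\Sigma_0-\varrho\,(R_k/s-D_k)+O(1).
\end{equation}
We claim that
\begin{equation}\label{eq:claimC}
\log\E\e^{\varrho\min_kG_k(Z)}\le\Sigma_0+\log\Xi_{J,n}+o(1).
\end{equation}

Suppose first that $|c_j-c_k|^2<(1-1/n)(r_k-r_j)$ for some $j<k$. Consider the schedule for $k$ that equals $j$ on $[s,u_1)$. Since $R_k-R_j\ge s^2(r_k-r_j)/2$, it gives
\[
\frac{R_k}s-D_k\ge(u_1-s)\Big(\frac{R_k-R_j}{su_1}-\frac{|c_j-c_k|^2}2\Big)\ge\frac{sL}{8n^3}.
\]
As $\varrho L\asymp t^{1/3}$, \eqref{eq:claimC} follows from \eqref{eq:single}.

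Otherwise, Lemma \ref{lem:comp} applies to $V_k=\ip{\eta_k}Z$ and $V'_k=B_{t-r_0}-B_{x_k'}$, where $x'_k=(1-1/n)x_k$. With \eqref{eq:GC} and the Cameron--Martin formula, it gives
\[
\E\e^{\varrho\min_kG_k(Z)}\le\e^{\Sigma_0+o(1)}\,\E\exp\Big(\varrho\min_k\big(\lambda x_k^2/2-\varrho x_k'-B_{x_k'}\big)\Big).
\]
By Brownian scaling, the last expectation is $\Xi_{J,n}+o(1)$. This proves \eqref{eq:claimC}.

Now apply Proposition \ref{prop:step}, with $\theta=O(t^{-1/3})$. By \eqref{eq:Jn}, \eqref{eq:phiC}, \eqref{eq:single} and \eqref{eq:claimC},
\[
\XX_{K'}(s',r_n)\le\XX_K(s,r_0)-(1-\varepsilon)2^{-1/3}\mathfrak a\,\frac{\lambda^{2/3}L}{s'}.
\]
The terms $\lambda^{2/3}L/s'$ add up to $(1+o(1))\int_I(\beta')^{2/3}\beta^{-1}\dd r$. Substituting $\beta=\sqrt2/\sigma$, $\mathrm dr=t\sigma^2\dd x$ and $\beta'=\sqrt2|\sigma'|/(t\sigma^4)$, we find that the blocks together lower the excess by at least
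\[
\big((1-\varepsilon)^2-o(1)\big)\frac{\mathfrak a}{\sqrt2}\,t^{1/3}\int_U\sigma^{1/3}|\sigma'|^{2/3}\dd x.
\]

It remains to cross the gaps before, between and after the blocks. Let $r(u)$ be the largest $r\in[0,t]$ such that $\beta\le u$ on $(0,r)$. It corresponds to an extreme point of the graph of $R$, so $f(r(u))=0$. Each block leads from $(s,r(s))$ to $(s',r(s'))$. Outside the blocks, we increase the tilt from $\inf\beta$ to $\sup\beta$ in $O(\sqrt t)$ steps $u\to u'$ of size at most $t^{-1/2}$, pruning each time at level $r(u)$. By Lemma \ref{lem:one} and \eqref{eq:dphi},
\[
\XX_{K'}(u',r(u'))\le\XX_K(u,r(u))+C\,\frac{r(u')-r(u)}t,
\]
so these steps cost $O(1)$ in total. For $u=\inf\beta$ we have $\phi(u,r(u))=\phi(u,0)$, and for $u=\sup\beta$ we have $r(u)=t$. Since $\varepsilon$ was arbitrary, \eqref{eq:mass} and \eqref{eq:end} prove Theorem \ref{thm:main} in Case C.\qed

\subsection{Proof of Theorem \ref{thm:sharp}}
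Assumption 1.1 of \cite{ABGH} implies Assumption \ref{as:A}, with $\sigma_k-1$ polynomially small in $t$. The centring $m^+$ found there then differs from \eqref{eq:mA} by $O(1)$. Assumption 1.2 of \cite{ABGH} implies Assumption \ref{as:B} by Taylor expansion, and their centring $m^-$ is \eqref{eq:mB}. So in all listed cases the upper bound follows by integrating the tail in Theorem \ref{thm:main}.

For the lower bound, let $M_t$ be the maximum of VSBBM. In (i), $M_t-m(t)$ is tight by \cite{Br,BH14,ABGH}. In (ii), $M_t-m(t)=O(\log t)$ in probability, by \cite[Theorem 1.1]{MZ} rescaled to growth rate one. Hence $\P(M_t<m(t)-\omega'(t))\le1/8$, where $\omega'=O(1)$ in (i) and $\omega'=O(\log t)$ in (ii).

The conditional probability of this event given the tree is below $1/2$ with probability at least $3/4$. By Doob's inequality, $n(s)\le2\e^s$ for all $s$ with probability at least $1/2$. Fix a tree with both properties. Taking ancestors as centres shows that the Gaussian process on its leaves belongs to $\TT(t,A_t,2)$. Its maximum has median at least $m(t)-\omega'(t)$. The mean of a convex function of a Gaussian vector is at least its median \cite{Kw}, which completes the proof.\qed

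\appendix
\section{Proof of Lemma \ref{lem:gauss}}\label{sec:app}
We use the notation of Subsection \ref{sec:AB}. The idea is that centres which are more correlated than a Brownian path admit a schedule cheaper than the standard one. This makes some $\Gamma_k$ large and $\Pi$ small. Otherwise Lemma \ref{lem:pers} applies.

Since $\Theta\ge t^{-3\ell/2}$, terms of size $O(t^{-2\ell})$ are negligible. For $j\ge1$ and any level $l$, put
\[
w_j\equiv c_j-c_{p(j)},\qquad\chi_{jl}\equiv\Delta_{jl}-\Delta_{p(j)l},\qquad S_l\equiv\tau^{-4}\Gamma_l+\tau^4.
\]

\emph{Step 1: Changing the schedule.} Let $q^-=q_{i-1}$ and $q^+=q_i$ be consecutive corners. Let $l>q^-$ and $q^-\le j\le q^+\wedge l$. The standard schedule for $l$ equals $q^-$ just below $\beta_i$ and $q^+\wedge l$ just above $\beta_i$. Let $b$ be one of these two levels. Let $d$ be one of the numbers $d_k$, $q^-<k\le q^+$, such that $d\ge|r_j-r_b|$ and, unless $b=l$, $a\equiv\tau^4/\sqrt d\le\rho_b$.

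Replace $b$ by $j$ on the corresponding interval of length $a$ next to $\beta_i$. On this interval, the integrand in \eqref{eq:cost} changes by
\[
\frac{r_j-r_b}2\Big(\frac{\beta_i^2}{u^2}-1\Big)+\Delta_{jl}-\Delta_{bl}\le Cad+\Delta_{jl}-\Delta_{bl}.
\]
The cost cannot decrease by more than $\Gamma_l$. Hence $\Delta_{bl}-\Delta_{jl}\le\Gamma_l/a+Cad\le C\sqrt d\,S_l$. By \eqref{eq:scales}, this contains the following four bounds.
\begin{enumerate}[label=(S\arabic*)]
\item If $l\ge\max\{j,p(j)\}$, then $\chi_{jl}\ge-C\sqrt{d_j}\,S_l$.
\item If $j\ge1$ is a corner and $l\ge j$, then $|\chi_{jl}|\le C\sqrt{d_j}\,S_l$.
\item If $q^-<l\le k\le q^+$ and $p(k)=q^-$, then $|\Delta_{q^-l}|\le C\sqrt{d_k}\,S_l$.
\item If $j\le l<p(j)$, then $\Delta_{jl}\ge-C\sqrt{d_j}\,S_l$.
\end{enumerate}

\emph{Step 2: A priori bounds.} Let $M_q=2\ell\tau/\rho_q$. If $\Gamma_q>M_q$ for some corner $q$, then $\Pi$ is negligible. So assume $\Gamma_q\le M_q$ for all corners. Then it suffices to bound the probability of
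\[
\GG\equiv\big\{\max_k\zeta_k-\zeta_q\le M_q\text{ for all corners }q\big\}.
\]
For an ordinary level $k$, \eqref{eq:zeta} gives $\zeta_k-\zeta_{p(k)}=\ip{w_k}Z+\mu_k$, where
\begin{equation}\label{eq:mu}
\mu_k=\Gamma_k+\sum_{q>k}\rho_q\chi_{kq}-\Gamma_{p(k)}-\frac{s'}2f_k.
\end{equation}
Note that $\rho_qS_q\le C/\tau$ and $M_{p(k)}\le C\tau^{-3}\sqrt{d_k}$. By (S1) and \eqref{eq:scales}, every term in \eqref{eq:mu} is therefore at least $-C\sqrt{d_k}/\tau$. Thus
\begin{equation}\label{eq:onG}
\ip{w_k}Z\le M_{p(k)}-\mu_k\le C\sqrt{d_k}/\tau\qquad\text{on }\GG.
\end{equation}
If $\mu_k>M_{p(k)}+2\sqrt{\ell\tau}\,|w_k|$, then $\P(\GG)$ is negligible. So we may assume that, for every ordinary $k$, each term in \eqref{eq:mu} is at most $C\sqrt\tau(|w_k|+\sqrt{d_k})$.

We have $|w_k|^2=d_k+2\Delta_{kp(k)}$. Here $\Delta_{kp(k)}$ equals $-\chi_{kk}$, and it also equals $\chi_{kp(k)}$. Use the first expression and (S1) if $p(k)<k$, and the second and \eqref{eq:scales} if $p(k)>k$. In both cases $|w_k|^2\le Cd_k+C\sqrt{d_k}\,|w_k|$, so $|w_k|\le C\sqrt{d_k}$. Hence $\Gamma_k$ and $\rho_q|\chi_{kq}|$, $q>k$, are at most $C\sqrt{\tau d_k}$.

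With \eqref{eq:scales} we conclude that, for all $k\ge1$ and $l\in\{k,p(k)\}$,
\begin{align}
S_l&\le C\tau^{-3}\sqrt{d_k},\label{eq:S}\\
|\chi_{jl}|&\le C\tau^{-3}\sqrt{d_jd_k}\qquad\text{if $j$ is ordinary and $l>j$ is a corner.}\label{eq:chi}
\end{align}

\emph{Step 3: Covariances.} Let $1\le j\le k$. By polarisation,
\[
e_{jk}\equiv\ip{w_j}{w_k}-\E\big[(B_{r_j}-B_{r_{p(j)}})(B_{r_k}-B_{r_{p(k)}})\big]=\chi_{jp(k)}-\chi_{jk}.
\]
Let $\delta=\tau^{-3}\sqrt{d_jd_k}$. We claim that
\begin{equation}\label{eq:cov}
e_{jk}\le C\delta,\qquad\text{and }|e_{jk}|\le C\delta\text{ if $j=k$ or if $j$ or $k$ is a corner.}
\end{equation}
Let $q^-<j\le q^+$, with consecutive corners $q^\pm$. We use \eqref{eq:S} throughout and distinguish four cases.

\emph{(a) $k>q^+$.} Then $k,p(k)\ge q^+$. If $j$ is a corner, (S2) bounds both terms of $e_{jk}$. If $j$ is ordinary, then $|\chi_{jp(k)}|\le C\delta$ by \eqref{eq:chi} and $\chi_{jk}\ge-C\delta$ by (S1). If in addition $k$ is a corner, then $|\chi_{jk}|\le C\delta$ by \eqref{eq:chi}.

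\emph{(b) $k\le q^+$ and $p(j)=q^-$.} By (S3), $|\chi_{jj}|=|\chi_{jq^-}|=|\Delta_{q^-j}|\le C\tau^{-3}d_j$. This settles $j=k$. If $j<k$, then $j$ is ordinary and $\chi_{jk}$ is bounded as in (a). The term $\chi_{jp(k)}$ is bounded by \eqref{eq:chi} if $p(k)=q^+$. If $p(k)=q^-$, it is bounded by the estimate just given, since then $d_j\le d_k$.

\emph{(c) $k<q^+$ and $p(j)=q^+$.} Then $p(k)=q^+$ and $e_{jk}=\chi_{jq^+}+\chi_{kq^+}-\Delta_{jk}$. The first two terms are $O(\delta)$ by \eqref{eq:chi}. The last is at most $C\delta$ by (S4), and it vanishes if $j=k$.

\emph{(d) $k=q^+=p(j)$.} Then $e_{jk}=\Delta_{q^-j}-\Delta_{q^-p(j)}-\chi_{jq^+}$. The first two terms are $O(\delta)$ by (S3), with \eqref{eq:S} applied to $l\in\{j,p(j)\}$. The last is $O(\delta)$ by \eqref{eq:chi}.

This proves \eqref{eq:cov}.

\emph{Step 4: Conclusion.} Let $F$ be the span of $w_{q_1},\dots,w_{q_\nu}$. By \eqref{eq:cov}, the Gram matrix of the vectors $w_{q_i}/\sqrt{L_i}$ is the identity up to $O(\tau^{-3})$. So $(\ip{w_{q_i}}Z)_{i\le\nu}$ has a density bounded by $C\prod_iL_i^{-1/2}$. Up to constants, its partial sums are the variables $\zeta_{q_i}-\zeta_0$. On $\GG$ we have $|\zeta_{q_i}-\zeta_0|\le2M_{q_i}$ for all $i$, and this event has probability at most
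\begin{equation}\label{eq:local}
C\prod_{i=1}^\nu\frac\tau{\rho_{q_i}\sqrt{L_i}}.
\end{equation}

Let $k$ be ordinary. Since $d_k$ is at most $\tau^{-6}$ times the length of its piece, \eqref{eq:cov} shows that the projection of $w_k$ onto $F$ has length at most $C\tau^{-3}\sqrt{d_k}$. Let $\bar w_k$ be the component of $w_k$ orthogonal to $F$, and $V_k=\ip{\bar w_k}Z/|\bar w_k|$. By \eqref{eq:onG}, all $V_k$ are at most $C/\tau$ on $\GG$, outside an event of negligible probability.

The $V_k$ are independent of the event estimated in \eqref{eq:local}. By \eqref{eq:cov}, they satisfy the hypothesis of Lemma \ref{lem:pers}, with one progression for each corner $q$ and adjacent piece. Each progression contributes a factor at most
\[
C\tau^7\rho_q^{-1}(L^*)^{-1/2}.
\]
This is also true for an empty progression, since the expression is then at least one. Multiply these factors and \eqref{eq:local}. Every inner corner contributes $\rho_q^{-3}$, while the two outer corners have $\rho_q^{-1}=\tau^5$. The result is at most $\tau^C\Theta$.\qed

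\end{document}
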